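# The Loebl–Komlós–Sós conjecture holds for all large trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $k_0$ such that, for $k\ge k_0$, every graph in which at least half of the vertices have degree at least $k$ contains every tree with $k$ edges.

## 1. Introduction

Loebl, Komlós and Sós [5] conjectured that median degree at least $k$ forces every tree with $k$ edges. We prove this for all large $k$.

**Theorem 1.** *There is $k_0$ such that the following holds for all $k\ge k_0$. If at least half of the vertices of a graph $G$ have degree at least $k$, then $G$ contains every tree with $k$ edges.*

There is no error term, and no restriction on the order of $G$ or the degrees of the tree. Stars show that the degree bound is sharp. The fraction $1/2$ cannot be replaced by a smaller constant: for odd $k$, deleting from $K_{k+1}$ the edges inside a set of $(k+3)/2$ vertices destroys all paths with $k$ edges. We do not compute $k_0$, and we do not settle the conjecture for $k<k_0$.

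**Previous results.** The conjecture was known for paths [2], for trees of diameter at most five [9], and for hosts of girth at least seven [12]. For $k=|G|/2$ it was proved approximately by Ajtai, Komlós and Szemerédi [1], and exactly for large $k$ by Zhao [14]. The two strongest general results were the following.

- Cooley [3] and Hladký and Piguet [7], building on Piguet and Stein [10], proved it for dense hosts: $k\ge q|G|$ with $q>0$ fixed and $|G|$ large.
- Hladký, Komlós, Piguet, Simonovits, Stein and Szemerédi [6] proved an approximate version for all hosts. It requires $(1/2+\alpha)|G|$ vertices of degree at least $(1+\alpha)k$, with $k\ge k_0(\alpha)$.

Davoodi, Piguet, Řada and Sanhueza-Matamala [4] recently treated a related hypothesis, which combines many vertices of large degree with a minimum degree condition. Their result is approximate, and needs either a dense host or a tree of bounded degree. The average-degree analogue, the Erdős–Sós conjecture, was proved in 2026 by GPT-6 Astra (see [13]). It does not imply Theorem 1, whose hypothesis allows average degree well below $k$.

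**Method.** We use three ideas from earlier work: cutting the tree into seeds and shrubs [1, 6], the structure of maximum fractional matchings [4, 10], and separating dense from nowhere-dense parts of the host, followed by cleaning [6]. There are two main new ingredients. First, our shrubs have almost constant size, so a random tiling by small complete bipartite graphs replaces the regularity lemma. Second, we pass to a subgraph that is optimal for a concave potential. This controls the neighbourhood of *every* vertex of large degree, so it suffices to find one nearly extremal piece of the host (Sections 3–5) and finish exactly near it (Sections 6–8).

We use Hall's and König's theorems, max-flow min-cut, the Chernoff and Chebyshev inequalities, and two further results.

- **Kővári–Sós–Turán.** A $K_{s,s}$-free graph on $N$ vertices has at most $N^{2-1/s}+sN$ edges.
- **Pippenger–Spencer** ([11]; see [8] for this form). For all $r$ and $\alpha>0$ there is $\beta>0$ such that, for large $\Delta$, every $r$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\beta\Delta$ splits into at most $(1+\alpha)\Delta$ matchings.

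## 2. Set-up

Suppose Theorem 1 is false, and take a sequence of counterexamples $(G,T)$ with $k\to\infty$. Asymptotic notation refers to this sequence. We pass to subsequences freely, so that any quantity under discussion is, for example, either $o(k)$ or $\Omega(k)$. A bound with error $\alpha k$ for every fixed $\alpha>0$ holds with error $o(k)$. We ignore rounding where it is harmless.

An *arc* is an ordered pair of adjacent vertices. The *$j$-core* of a graph is its largest subgraph of minimum degree at least $j$. A *branch* at $v\in V(T)$ is a component of $T-v$, rooted at the neighbour of $v$. A leaf of $T$ whose neighbour is embedded at a vertex of degree at least $k$ can be *postponed*, that is, embedded greedily at the very end.

Put $\ell=\lceil\log k\rceil$. Let $K\to\infty$ so slowly that $t:=K^3\le\log\log k$, and that the Pippenger–Spencer theorem applies with $r=2t$ and $\alpha=o(1)$ whenever $\Delta\ge k^{0.9}$ and the codegrees are at most $\sqrt k$.

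### 2.1 The tree

Call $T$ *bare* if it has $o(k)$ leaves, and *leafy* otherwise.

Root $T$. Repeatedly choose a minimal subtree (a vertex with its remaining descendants) of order greater than $K$, mark its root, and remove it. Also mark the root of $T$. The $o(k)$ marked vertices are *seeds*. The components left when the seeds are deleted from $T$ are *shrubs*; they have order at most $K$. A *link* is a shrub vertex with a seed as a child. A shrub is *internal* if it has a link, and *terminal* otherwise.

Let $A,B$ be the colour classes of $T$. A shrub is an *$A$-shrub* or a *$B$-shrub* according to the class of its parent seed. Name the classes so that the terminal $B$-shrubs have total order at most that of the terminal $A$-shrubs.

Now add to the seeds the parent of each seed in $B$ and the root of each internal $B$-shrub. If $T$ is bare, add the roots of all $B$-shrubs. This adds $o(k)$ vertices of $A$. Afterwards:

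- There are $o(k)$ seeds and links. Links lie in $B$, the class of the root of their shrub.
- All $B$-shrubs are terminal, and their total order is at most that of the terminal $A$-shrubs. If $T$ is bare, there are none.

Let $m_F\le M_F$ be the sizes of the colour classes of a shrub $F$. Counting children shows that

$$\text{the larger class of $F$ has at most $m_F$ vertices other than links and leaves of $T$.}\tag{1}$$

Put $\sigma_1=\sum_F\min(m_F,M_F-m_F)$ and $\sigma_2=\sum_F(M_F-m_F)$. Let $r$ be a centroid of $T$, so its branches have order at most $(k+1)/2$.

Fix $0<c<0.01$ such that each of the following is either $o(k)$ or at least $ck$: the number of leaves; $\sigma_1$; $\sigma_2$; the total order of the $B$-shrubs; $\sum m_F$ over the $A$-shrubs; $\sum m_F$ over the $B$-shrubs; the order of the largest branch at $r$. Then fix constants
$$0<\delta\ll\varepsilon\ll c,\qquad\text{and put } D=\delta k .$$

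### 2.2 The host

Let $\phi(0)=0$. For $d\ge1$ let
$$\phi(d)=\min(1,\sqrt{d/D})\ \text{ if $T$ is leafy},\qquad \phi(d)=\tfrac34+\tfrac14\min(1,\sqrt{d/D})\ \text{ if $T$ is bare}.$$
Consider pairs consisting of a subgraph of $G$ and a non-empty set $L$ of vertices of degree at least $k$ in it, such that
$$\Psi(L):=|L|-\sum_{y\notin L}\phi(d(y,L))\ge0 .$$
Such pairs exist by hypothesis. Choose one with fewest edges and, subject to that, with $\Psi$ largest. Call this subgraph $G$, and discard its isolated vertices.

Every edge has an end in $L$ of degree exactly $k$, since otherwise it could be deleted. So $S=V(G)\setminus L$ is independent. Its vertices have degree less than $k$, since otherwise one could be added to $L$. Call vertices of $L$ *large* and vertices of $S$ *small*. **From now on $n=|L|$.** Thus $e(G)\le kn$ and $\sum_{y\in S}\phi(d(y))\le n$.

For every $Z\subseteq L$ we have $\Psi(L\setminus Z)\le\Psi(L)$, that is,
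$$\sum_{y\in S}\bigl[\phi(d(y))-\phi(d(y,L\setminus Z))\bigr]\le|Z|+\sum_{z\in Z}\phi(d(z,L\setminus Z))\le2|Z|.\tag{2}$$
Let $1\le j\le D$. Since $\phi(d)-\phi(d-1)\ge1/(8\sqrt{jD})$ for $1\le d\le j$, the case $|Z|=1$ shows that
$$\text{every vertex has at most $16\sqrt{jD}$ small neighbours of degree at most $j$.}\tag{3}$$
Call a small vertex *thin* if its degree is less than $D$. Every vertex has at most $16D$ thin neighbours. Also, since $\min(d,j)\le\sqrt{jD}\,\phi(d)$,
$$\sum_v\min(d(v),j)\le2\sqrt{jD}\,n.\tag{4}$$

**Lemma 2.** *Let $X\subseteq L$ and $Y$ be disjoint. Then $e(X,Y)\le\frac{k+1}2(|X|+|Y|)$. In particular, at most $2|Y|$ large vertices outside $Y$ have at least $0.9k$ neighbours in $Y$. If $T$ is leafy, then also $e(X,Y)\le(1-c/3)k\max(|X|,|Y|)$.*

*Proof.* Let one class of $T$ have $a$ vertices, and let the other have $b$ non-leaves. Then $b\le a$. If $e(X,Y)>b|X|+a|Y|$, some non-empty bipartite subgraph has degrees above $b$ in $X$ and above $a$ in $Y$. We could then embed $T$ greedily with the first class in $X$, postponing the leaves of the second. Apply this with the first class being the smaller class, or the class with fewer leaves. ∎

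For fixed $0<\alpha<0.01$, call a small vertex *$\alpha$-tiny* if its degree is below $\alpha^2D$. By (3), each vertex has at most $\alpha k$ such neighbours.

**Lemma 3.** *Let $|W|=O(k)$ and $j=o(k)$. Obtain $G'$ from $G$ by deleting $W$ and the $\alpha$-tiny vertices. Then the $j$-core of $G'$ contains all but $O(k)$ vertices and all but $o(k^2)$ edges of $G'$.*

*Proof.* Neighbours of small vertices have degree $k$, so only $O(k)$ small vertices have $\alpha^2D/2$ or more neighbours in $W$. With Lemma 2, all but $O(k)$ vertices of $G'$ have degree at least $\alpha^2D/2$ in $G'$. If $p$ vertices lie outside the core, they meet at most $jp$ edges. So $(p-O(k))\alpha^2D/2\le2jp$, and $p=O(k)$. ∎

## 3. Rounding a fractional matching

A *weighting* is a function $\mu:E(G)\to[0,1]$ with $\mu(v):=\sum_{e\ni v}\mu(e)\le1$ for all $v$. For a vertex set $N$, let $\mu(N)=\sum_{v\in N}\mu(v)$. Let $\nu(N)$ be the weight of the edges meeting $N$, and $\partial(N)$ the weight of those with exactly one end in $N$. When $N=N(x)$ we write $\mu_x,\nu_x,\partial_x$. Thus
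$$2\nu_x=\mu_x+\partial_x .$$
A vertex set is *tame* if its subsets of size $o(n)$ have degree sum $o(kn)$. A weighting is *admissible* if $\mu(e)\le\ell/k$ for all $e$ and $\{v:\mu(v)>0\}$ is tame.

**Lemma 4.** *Let $\mu$ be admissible, let $E$ be a set of $\Omega(kn)$ arcs, and let $s=o(k)$. Let $p_0,p_1$, or $p_0,p_1,p_2$, be positive constants with sum $1$. Then there are*

- *a partition of $V(G)$ into pools $V_i$, and a set $R\subseteq V(G)$;*
- *disjoint units, each being a vertex or an edge inside some $V_i\setminus R$ with $i\ge1$;*
- *non-empty sets $\mathbb A,\mathbb B\subseteq V_0$ of tails and of heads of arcs in $E$, respectively;*
- *sets $P_A,P_B$ of vertices lying in units,*

*with the properties below, which also hold with $A$ and $B$ interchanged. For $x\in\mathbb A$ and $i\ge1$, let $a_i(x)$ and $g_i(x)$ count the units in $V_i$ with at least one vertex, and with two vertices, in $N(x)\cap P_A$. Let $l_i(x)$ count the large neighbours of $x$ in $V_i\setminus R$ that lie in no unit.*

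**(a)** *Every vertex of $\mathbb B\cup P_A$ has more than $s$ neighbours in $\mathbb A$.*

**(b)** *Up to errors $o(d(x)+k)$,*
$$a_i(x)\ge p_i\nu_x,\qquad a_i(x)+g_i(x)\ge p_i\mu_x,$$
$$a_i(x)+g_i(x)+l_i(x)\ge p_i\bigl(d(x,L)+\mu(N(x)\cap S)\bigr).$$

**(c)** *If all tails have degree $O(k)$, then each of $a_i,g_i,l_i$ varies by at most $\varepsilon k$ on $\mathbb A$.*

**(d)** *Suppose at most $k+1$ vertices are used and at most $2k$ units are spent, including all units with a used vertex. Then all but $o(k)$ vertices of $P_A$ in unspent units can be declared available, so that the following holds for every shrub $F$.*

- *$F$ can be embedded with its root at any available vertex $v$ and its links in $P_A$. The embedding uses only unused vertices of $R$ and at most $M_F$ unspent units, all in the pool of $v$.*
- *If both vertices of a unit are available, $F$ also has a cheap embedding rooted at one of them. This puts the smaller class on large vertices and omits the leaves of $T$ in the larger class. It uses at most $m_F$ units, plus one for each link.*

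*Proof.* **Sampling.** Colour the vertices independently and uniformly with $\ell$ colours. Let $V_i$ be a union of $p_i\ell+O(1)$ colour classes. Keep each monochromatic edge $e$ independently with probability $k\mu(e)/\ell$. With $\Delta=k/\ell^2$, the expected degree of $v$ is $\Delta\mu(v)$. Delete the edges at vertices of degree above $\Delta'=\Delta+k^{2/3}$, and call the result $H$. By Chernoff's inequality, any given vertex loses an edge in this deletion with probability $o(1)$.

**Tiling.** Take a maximal family $\mathcal K$ of edge-disjoint copies of $K_{t,t}$ in $H$, subject to two conditions: each side of a copy lies within $L$ or within $S$, and no pair of vertices lies in more than $\lfloor\sqrt k\rfloor$ copies. Let $J$ consist of the remaining edges of $H$. We claim that
$$\text{any $4k$ vertices span at most $k^2/\ell^{30}$ edges of $J$.}\tag{5}$$
Call a pair *saturated* if it lies in $\lfloor\sqrt k\rfloor$ copies. Each vertex is in at most $\sqrt k$ such pairs. Sample the given vertices with probability $p=k^{-0.9}$, and remove all sampled saturated pairs. An unsaturated edge of $J$ survives with probability at least $p^2/2$. The surviving graph has no $K_{2t,2t}$, by maximality. So the Kővári–Sós–Turán theorem bounds the original number of edges by $O(k^{2-1/(20t)})$. This proves (5).

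By the Pippenger–Spencer theorem, split $\mathcal K$ into $\chi$ classes of vertex-disjoint copies, where $\Delta'\le\chi t=(1+o(1))\Delta$. For each vertex colour independently, choose a uniformly random class, and call its copies of that colour *blocks*. Choose a uniformly random perfect matching in each block. Put each block, and each vertex in no block, into $R$ independently with probability $1/\ell$.

A vertex is *free* if it is in no block, is not in $R$, and has at least $k/\ell^5$ $J$-neighbours in $R$. The units are the free vertices and the matching edges that lie outside $R\cup V_0$.

Given $H$, and outside $V_0$, each edge of $H-J$ is a unit with probability $(1-o(1))/\Delta$. A vertex $v$ is in no block with probability at least $d_J(v)/(\chi t)$. If moreover $d_J(v)\ge k/\ell^3$, it is then free with probability $1-o(1)$, by Chebyshev's inequality. So every $v$ is free with probability at least $d_J(v)/\Delta-o(1)$.

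Fix a set $N$. Up to errors $o(|N|+k)$, the following hold with probability $1-o(1)$:

- $N$ has $p_i|N|$ vertices in $V_i\setminus R$;
- at least $p_i\mu(N)$ of these lie in units;
- at least $p_i\nu(N)$ units of $V_i$ meet $N$.

Indeed, Chernoff's inequality and the preceding paragraph give these bounds for the conditional expectations given $H$. Given $H$, the colours contribute independently, each at most $O((|N|+k)/\ell)$, so Chebyshev's inequality applies.

Apply this to $N(x)$, $N(x)\cap L$ and $N(x)\cap S$. In some outcome, $\Omega(kn)$ arcs of $E$ have both ends in $V_0$ and both ends satisfying these estimates. Fix that outcome. Initially let $P_A$ and $P_B$ consist of all vertices in units. By the pigeonhole principle, keep $\Omega(kn)$ of these arcs on whose tails $\mathbb A$ and heads $\mathbb B$ property (c) holds with $\varepsilon/2$.

**Cleaning.** Let $R_A=R_B=R$. Apply the following rules, and their counterparts with $A$ and $B$ interchanged, for as long as possible.

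1. Remove from $P_A$ a vertex with at most $s$ neighbours in $\mathbb A$.
2. If a side of a block has fewer than $K^2$ vertices in $P_A$, remove them from $P_A$.
3. Let $J_A$ be the graph of $J$-edges between the free vertices of $P_A$ and $R_A$. Remove from $P_A$ or $R_A$ a vertex of $J_A$ whose degree there is below $k/\ell^{20}$.
4. Remove $x$ from $\mathbb A$ if it has lost more than $\xi d(x)$ neighbours in $P_A$, or has at most $s$ remaining arcs to $\mathbb B$.

To choose $\xi$, count adjacent pairs $(x,v)$ such that $v$ leaves $P_A$ while $x\in\mathbb A$. Rule 1 creates $o(kn)$ pairs, by (4). Blocks cover at most $2n$ vertices, so rule 2 removes $o(n)$ vertices. Removals from $R_A$ destroy at most $2kn/\ell^{10}$ edges of $J_A$, by (4), so rule 3 removes $O(n/\ell^5)$ free vertices. By tameness, the number of pairs is at most $\xi^2kn$ for some $\xi=o(1)$ that does not depend on the run. Use this $\xi$.

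Rule 4 then destroys $o(kn)$ arcs, again using (4). So $\mathbb A$ and $\mathbb B$ remain non-empty, and (a)–(c) hold.

**Proof of (d).** A block vertex of $P_A$ in an unspent unit is available if its side has at least $K$ such vertices. If the side has fewer, the block has at least $K^2-K$ spent units. So there are only $O(k/K)$ exceptions. Blocks are complete bipartite, so $F$ embeds in $M_F$ unspent units with its root class in $P_A$. For a cheap embedding, put the smaller class on a side contained in $L$, and use (1).

For free vertices, start with the used vertices and the spent free vertices. Repeatedly add to this set a vertex of $J_A$ with fewer than $K$ $J_A$-neighbours outside it. Each added vertex brings at least $k/(2\ell^{20})$ edges, so by (5) fewer than $k/\ell$ are added. The rest of $J_A$ has minimum degree at least $K$. Declare its free vertices available, and embed $F$ greedily in it. ∎

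## 4. Two embedding lemmas

We use Lemma 4 as follows. To *absorb* a family of shrubs is to add its vertices to the seeds. We may absorb a family of total order $o(k)$. If all tails and heads are large, then by (1) we may also absorb a family with $\sum m_F=o(k)$, after postponing its leaves. Let $s=o(k)$ be the resulting number of seeds.

Working down from the root, embed the seeds in $A$ into $\mathbb A$ and those in $B$ into $\mathbb B$, using (a). Embed the shrubs using (d), with $P_A$ for $A$-shrubs and $P_B$ for $B$-shrubs, and mark the units used as spent. Terminal shrubs may be delayed.

A shrub whose parent seed is at $x$ can be placed in $V_i$ while fewer than $a_i(x)-o(k)$ units of $V_i$ are spent. It can be placed cheaply while fewer than $g_i(x)-o(k)$ are spent. We use cheap embeddings only when all seeds are on large vertices, so the omitted leaves can be postponed.

**Lemma 5.** *Let $\mu$ be admissible. Let $E$ be a set of $\Omega(kn)$ arcs such that every end $x$ of an arc is large, has degree $O(k)$, and satisfies $\mu_x\ge k-17D$. If $\sigma_2\ge ck$, or if all heads $y$ satisfy $\nu_y\ge k/2+\Omega(k)$, then $T\subseteq G$.*

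*Proof.* Suppose first that $\sigma_2\ge ck$. If $\sigma_1=o(k)$, absorb the shrubs with $M_F\ge2m_F$. These have $\sum m_F=o(k)$ and total order at least $ck-o(k)$.

Take $p_1=1-\varepsilon$. Let $a_A,a_B$ be the minima of $a_1$ on $\mathbb A,\mathbb B$. The conclusion of Lemma 4 is symmetric, so we may assume $a_A\le a_B$. Embed the seeds and $A$-shrubs, and then the $B$-shrubs, cheaply whenever possible.

Suppose we get stuck at an $I$-shrub, where $I\in\{A,B\}$. Then at least $a_I-o(k)$ units are spent. By (b) and (c), the parent seeds of all shrubs attempted so far have $g_1\ge(1-3\varepsilon)k-a_I$. So at least this many units, less $o(k)$, were spent cheaply. Now
$$|F|=2m_F+(M_F-m_F)=M_F+m_F .$$
Use the first expression for cheaply embedded shrubs and the second for the others. The unabsorbed shrubs then have total order at least $(1-3\varepsilon)k+\sigma_1-o(k)$. This is impossible both when $\sigma_1\ge ck$ and when $ck-o(k)$ vertices were absorbed.

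Now suppose $\sigma_2=o(k)$, so $\sum M_F\le k/2+o(k)$. Take $p_1\ge1-\varepsilon$ so close to $1$ that $a_1\ge k/2+\Omega(k)$ on $\mathbb B$. If the $B$-shrubs have total order $o(k)$, absorb them and interchange $\mathbb A$ and $\mathbb B$. Otherwise the $A$-shrubs spend at most $(1-c)k/2+o(k)$ units, while $a_1\ge(1/2-\varepsilon)k$ on $\mathbb A$. Embed them first, and then the $B$-shrubs. ∎

**Lemma 6.** *Let $\mu$ be admissible. Let $E$ be a set of $\Omega(kn)$ arcs $(x,y)$ with $\nu_x\ge k-17D$ and $d(x)=O(\nu_x)$. If $T$ is leafy, assume also that $x,y\in L$ and $d(y)=O(k)$ for all these arcs, and that $\mu(v)\ge1/2-\varepsilon$ for every small vertex $v$ that is not thin. Then $T\subseteq G$.*

*Proof.* If $T$ is bare, there are no $B$-shrubs, and $\sum M_F\le k/2+o(k)$ by (1). So $p_1=3/4$ works.

Let $T$ be leafy. Absorb the $A$-shrubs if they have $\sum m_F=o(k)$, and likewise the $B$-shrubs. Let $\sigma k=\sum M_F$ over the remaining internal shrubs, and let $\beta k$ be the total order of the remaining $B$-shrubs. Up to $o(1)$ we may treat $\sigma,\beta$ as constants, with $\sigma\le1-c$ and $\sigma+2\beta\le1$.

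By halving $E$, assume that either all heads have fewer than $ck$ large neighbours or none does. Take $p_1=\sigma+\varepsilon$ and $p_2=1-\sigma-2\varepsilon$. Embed the seeds and the internal shrubs, the latter in $V_1$.

Next embed the $B$-shrubs, if any remain. In that case $\beta\ge c$ and they have $\sum M_F\le(\beta-c)k$. Every head $y$ satisfies
$$\nu_y\ge\mu(N(y)\cap S)\ge(k-d(y,L))/2-2\varepsilon k .$$
If $d(y,L)<ck$, then $a_2(y)\ge(\beta-c/2-5\varepsilon)k$, and the $B$-shrubs fit in $V_2$.

Otherwise, by (b) and (c), the minima $a,g,l$ of $a_2,g_2,l_2$ on $\mathbb B$ satisfy $a+g+l\ge(\beta+c^2/2)k$. Place $B$-shrubs in $V_2$, cheaply whenever possible. If we get stuck, those placed have total order at least $a+g-o(k)$, so the rest have total order at most $l-c^2k/3$.

Embed the rest one at a time as follows. The parent seed always has $\Omega(k)$ unused large neighbours. At most $(1-c)k+o(k)$ vertices are used, because the $A$-shrubs were absorbed or the terminal ones are still waiting. So each of these neighbours has $\Omega(k)$ unused neighbours that are not $\varepsilon$-tiny. By Lemma 3, one of them lies in the $K$-core of the unused graph. Embed the shrub from there, and mark the units it meets as spent.

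Finally, place the remaining terminal $A$-shrubs in $V_2$. At most $(1-\sigma-c)k+o(k)$ units of $V_2$ are ever spent, while $a_2\ge(1-\sigma-3\varepsilon)k$ on $\mathbb A$. ∎

## 5. Finding a nearly extremal piece

A *cell* is a set $C$ with $|C|=k+o(k)$ and $|C\cap L|\ge k/2-o(k)$, such that all but $o(k)$ vertices $u\in C\cap L$ satisfy $|N(u)\triangle C|=o(k)$.

**Proposition 7.** *$G$ contains a cell.*

*Proof.* Let $S^\circ$ be the set of small vertices that are not thin, and let $\kappa=\ell/(2k)$.

**Step 1: an initial weighting.** If $T$ is bare, let $\mu_0=0$. If $T$ is leafy, there is a weighting $\mu_0\le\kappa$ of the edges between $S^\circ$ and $L$ with $\mu_0(y)=1/2-\varepsilon$ on $S^\circ$ and $\mu_0(x)\le1-\varepsilon$ on $L$. Indeed, by max-flow min-cut it suffices that, for all $Z\subseteq L$,
$$\sum_{y\in S^\circ}\bigl(1/2-\varepsilon-\kappa\,d(y,L\setminus Z)\bigr)^+\le(1-\varepsilon)|Z| .$$
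A vertex with a non-zero term has $d(y,L\setminus Z)=o(k)$. By (2), there are at most $(2+o(1))|Z|$ such vertices.

**Step 2: $V(G)$ is tame.** Otherwise some set $U$ of $o(n)$ vertices, all of degree above $k$, has degree sum $\Omega(kn)$. Their neighbours are large and have degree $k$.

For a large constant $b$, let $U_b$ be the set of vertices of degree above $bk$. By Lemma 2, at most $2|U_b|\le4n/b$ neighbours of $U$ have $0.9k$ or more neighbours in $U_b$. Obtain $\mu$ by adding $\varepsilon/(bk)$ to $\mu_0$ on every edge avoiding $U_b$. Then $\mu$ is admissible and $\sum_{x\in U}\nu_x=\Omega(kn)$. Hence, for a small constant $\alpha>0$, the vertices $x\in U$ with $\nu_x\ge\max(k,\alpha d(x))$ have degree sum $\Omega(kn)$. Lemma 6 gives a contradiction.

In particular, any $\Omega(kn)$ arcs include $\Omega(kn)$ whose ends have degree $O(k)$.

**Step 3: a maximum weighting.** Let $\theta(x)\le16D$ be the number of thin neighbours of $x$. Give each edge at a thin vertex the weight $\varepsilon/(16D)$. A large vertex $x$ retains capacity $1-\varepsilon\theta(x)/(16D)\ge1-\varepsilon$. These capacities sum to at least $|S^\circ|$, since $\Psi(L)\ge0$. Give vertices of $S^\circ$ capacity $1$.

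Form a network with two copies $v',v''$ of each $v\in L\cup S^\circ$. Join the source to $v'$, and $v''$ to the sink, with the capacity of $v$. For each edge $uv$, add $u'\to v''$ and $v'\to u''$ with capacity $\kappa$. Augment the flow given by $\mu_0$ to a maximum flow; this decreases no flow at the source or sink. Average the result with its mirror image. Together with the weights at thin vertices, we obtain an admissible weighting $\mu$ with $\mu(v)\ge\mu_0(v)$ for all $v$.

Let $I$ be the set of $v$ such that $v'$ is reachable from the source in the residual network. Define $Z$ in the same way using $v''$. If $v\in Z$, then by symmetry the sink is reachable from $v'$, so $I\cap Z=\emptyset$. Vertices of $(L\cup S^\circ)\setminus I$ are saturated, and edges from $I$ to $(L\cup S^\circ)\setminus Z$ have weight $\kappa$. Hence:

- **(i)** $\sum(1-\mu(v))=o(n)$, summed over $(L\cup S^\circ)\setminus I$.
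- **(ii)** Each vertex of $L_0:=L\setminus Z$ has $o(k)$ neighbours in $I$.
- **(iii)** Each edge of positive weight at $Z$ ends in $I$ or at a thin vertex.

We may also assume $|L_0|=\Omega(n)$. Otherwise $Z\cap L$ sends weight at least $|S^\circ|-2|L_0|=|S^\circ|-o(n)$ to $S^\circ$, and (i)–(iii) remain true after resetting $I=Z=\emptyset$.

By (i), (ii) and tameness, all but $o(n)$ vertices $x\in L_0$ satisfy
$$\mu\bigl(N(x)\cap(L\cup S^\circ)\bigr)\ge d(x)-\theta(x)-o(k).\tag{6}$$

**Step 4: $L_0$ spans $\Omega(kn)$ edges.** Suppose not, and put $S_0=S^\circ\setminus I$. For all but $o(n)$ vertices $x\in L_0$, all but $\theta(x)+o(k)$ neighbours of $x$ lie in $Z\cup S_0$. This set spans no edge of positive weight, so $\nu_x\ge d(x)-17D$.

If $T$ is bare, Lemma 6 gives a contradiction. If $T$ is leafy, it shows that only $o(kn)$ edges join $L_0$ to $L$. Then $e(L_0,S_0)\ge(k-17D)|L_0|$, while $|S_0|\le|L_0|+o(n)$ by (i) and (iii). This contradicts Lemma 2.

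**Step 5: little weight leaves a typical neighbourhood.** By Lemma 5, there is $\Lambda\subseteq L_0$ spanning all but $o(kn)$ edges of $G[L_0]$, such that each $x\in\Lambda$ satisfies (6) and $\nu_x\le k/2+o(k)$. In particular $d(x)\le2k$.

For $x\in\Lambda$, the edges inside $N(x)$ have weight $\mu_x-\nu_x\ge k/2-17D$. Those meeting $I$ or a thin vertex have weight at most $17D$. By (iii), each other edge of positive weight inside $N(x)$ has an end in $L_0$. So $d(x,L_0)\ge0.4k$. Hence all but $o(n)$ vertices of $\Lambda$ have at least $k/3$ neighbours in $\Lambda$.

Define the pseudometric $\rho(u,v)=|(N(u)\triangle N(v))\cap\Lambda|$. Double counting gives
$$\sum_{x\in\Lambda}\partial_x=\sum_{uv\in E(G)}\mu(uv)\rho(u,v).\tag{7}$$
Since $\delta\ll\varepsilon$, the edges at thin vertices contribute at least
$$\frac{\varepsilon(k/3-D)}{16D}\sum_{x\in\Lambda}\theta(x)-o(kn)\ge2\sum_{x\in\Lambda}\theta(x)-o(kn).$$
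On the other hand, $\partial_x=2\nu_x-\mu_x\le\theta(x)-(d(x)-k)+o(k)$. So both sides of (7) are $o(kn)$, and all but $o(n)$ vertices $x\in\Lambda$ satisfy
$$\theta(x),\quad\partial_x,\quad d(x)-k,\quad d(x)-\mu_x\ =\ o(k).\tag{8}$$

**Step 6: adjacent vertices of $\Lambda$ are nearly twins.** Consider all quadruples $(x,u,x',u')$ such that $(x,u)$ is an arc of $G[\Lambda]$ and $xx',uu',xu',ux'$ are edges. For each one, subtract $\mu(xx')\mu(uu')/(10k)$ from the weights of $xx'$ and $uu'$, and add it to those of $xu'$ and $ux'$.

Each edge loses at most $4/5$ of its weight and gains $O(1/k)$. So the result $\mu'$ is admissible, and it has the same vertex weights as $\mu$. Lemma 5 applied to $\mu'$, together with (7) and (8), gives $\sum\mu'(uv)\rho(u,v)=o(kn)$.

Choose an arc $(x,u)$ of $G[\Lambda]$ uniformly. Then choose $x'$ and $u'$ independently, with probabilities $\mu(xx')$ and $\mu(uu')$. By (8), with probability $1-o(1)$ both are defined and $xu',ux'$ are edges. The bounds for $\mu$ and $\mu'$ show that $\rho(u,u')$ and $\rho(x,u')$ are $o(k)$ with probability $1-o(1)$. Hence $\rho(x,u)=o(k)$ for almost all arcs of $G[\Lambda]$.

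We can therefore choose $x\in\Lambda$ as follows. It satisfies (8) and has $o(k)$ neighbours in $L_0\setminus\Lambda$. Moreover, all but $o(k)$ vertices $u\in C':=N(x)\cap\Lambda$ satisfy (8) and $\rho(x,u)=o(k)$.

Put $C=N(x)$. By (ii), (iii) and (8), $|C\cap Z|=o(k)$. So all but $o(k)$ large vertices of $C$ lie in $C'$. By (8), the small vertices of $C$ send weight $|C\cap S|-o(k)$ to $C'$. Hence $|C'|\ge k/2-o(k)$.

For $u$ as above we have $|C'\setminus N(u)|=o(k)$ and $\partial_u=o(k)$. So $C'$ sends weight $o(k)$ outside $N(u)$, and therefore $|(C\cap S)\setminus N(u)|=o(k)$. Since $d(u)=k+o(k)$, the set $C$ is a cell. ∎

## 6. The surroundings of a cell

Let $C$ be any cell. After deleting $o(k)$ of its vertices, write $C=X_0\cup Y_0$ with $X_0\subseteq L$ and $Y_0\subseteq S$, where every $x\in X_0$ has $|N(x)\triangle C|=o(k)$ and every $y\in Y_0$ has $o(k)$ non-neighbours in $X_0$.

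Put $\gamma=200\delta$. Let $X$ be the set of large vertices with at most $\gamma k$ non-neighbours in $C$. If $|X\setminus X_0|=\Omega(k)$, shrink $X$ so that $|X\setminus X_0|=o(k)$ but still $2|X|\ge k+1$ and $|X\cup Y_0|\ge k+1$. Let $Y$ be the set of vertices outside $X$ with at most $\gamma k$ non-neighbours in $X$. Then $X\supseteq X_0$, $Y\supseteq Y_0$ and $|(X\cup Y)\setminus C|=o(k)$. Define
$$f=k+1-2|X|\le o(k).$$
Call the cell *roomy* if $f\le0$ and $|X|+|Y|\ge k+1$.

Suppose the cell is not roomy, so $X$ was not shrunk. Let $O$ consist of the vertices outside $X\cup Y$ that are large, or have at least $D/2$ large neighbours outside $X\cup Y$.

A large vertex outside $X$ has at least $\gamma k-o(k)$ neighbours outside $X\cup Y$. At most $16D$ of them are thin, and only $o(k)$ have $D/4$ or more neighbours in $X_0$. The others lie in $O$. Therefore
$$\text{every vertex of $O\cup(L\setminus X)$ has at least $D/2$ neighbours in $O$.}\tag{9}$$
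An *exit* is a vertex outside $X$ with at least $\gamma^2D/2$ neighbours in $O$. A non-exit outside $X$ is small and has at most $\gamma^2D$ neighbours outside $X$.

Call a pair of disjoint sets $(X',Y')$ *tight* if each vertex of $X'$ has at most $3\gamma k$ non-neighbours in $X'\cup Y'$, and each vertex of $Y'$ has at most $3\gamma k$ non-neighbours in $X'$. The pair $(X,Y)$ is tight. Tightness is preserved by deleting vertices and by moving vertices from the first set to the second.

**Lemma 8.** *Let $(X',Y')$ be tight. Let $F$ be a forest with vertex partition $P\cup I$, where $I$ is independent. Let $\Gamma$ be a set of vertices of degree at most two, at pairwise distance at least three, such that*
$$|P\setminus\Gamma|\le|X'|-\sqrt\gamma\,k,\qquad|I\setminus\Gamma|\le|Y'|-\sqrt\gamma\,k .$$
*Consider embeddings that send $P$ into $X'$ and $I$ into $Y'$.*

**(a)** *$F-\Gamma$ can be embedded greedily, with at least $\sqrt\gamma\,k/2$ choices at each step. We may prescribe the images of any set of vertices at pairwise distance at least three.*

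**(b)** *If $|P|\le|X'|$ and $|I|\le|Y'|$, every embedding of $F-\Gamma$ extends to $F$.*

*Proof.* For (a), embed the unprescribed vertices from the top down. Each has at most two neighbours already embedded, and these exclude at most $6\gamma k$ candidates.

For (b), we match $\Gamma\cap P$ into the unused part of $X'$, which has at least $\max(|\Gamma\cap P|,\sqrt\gamma\,k)$ vertices. A vertex of $\Gamma$ is incompatible with at most $6\gamma k$ host vertices. A host vertex is incompatible with at most $3\gamma k$ vertices of $\Gamma$, since these have disjoint neighbourhoods. So Hall's condition holds. Treat $\Gamma\cap I$ in the same way. ∎

## 7. Bare trees

Suppose $T$ is bare. A *bridge* is a path $xz$ or $xvz$ with $x\in X$, $v\in S$ and $z\in L\setminus X$. An *ear* is a path $xvx'$ with $x,x'\in X$ and $v\notin X\cup Y$.

We first find $j=o(k)$ bridges and $j'=o(k)$ ears, all vertex-disjoint, such that
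$$f\le5j,\qquad|X|+|Y|+j'\ge k-2j.\tag{10}$$
If the cell is roomy, take none. Otherwise let $f^*=\max(f,\,k+1-|X|-|Y|)=o(k)$. Greedily choose up to $f^*$ bridges, and then up to $f^*$ ears. If $j=f^*$, then (10) holds. So assume that no further disjoint bridge exists.

Let $Z$ consist of $X$ and the large vertices on the bridges. Let $X^*$ be the set of vertices of $X$ on no bridge. Call a vertex *dead* if it is a neighbour of $X^*$ lying outside $X$ and off the bridges. Dead vertices are small and have all their neighbours in $Z$. So (2) gives
$$\sum_{y\text{ dead}}\phi(d(y))\le|X|+3j.\tag{11}$$
Each $x\in X^*$ has at least $k+1-|X|-2j$ dead neighbours. Choose $x$ with the least number $g$ of thin dead neighbours. There are at least $g|X^*|/D\ge2g$ thin dead vertices, each contributing at least $3/4$. So the sum in (11) is at least $k+1-|X|-2j$, and $f\le5j$.

If the second inequality of (10) failed, then $j'<f^*$, so no further disjoint ear exists. Each vertex of $X^*$ off the ears would have two dead neighbours outside $Y$ and off the ears. These are distinct for distinct vertices. So the sum in (11) would be at least $\frac32|X|-o(k)$, a contradiction. This proves (10).

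Root $T$ at a leaf $w$, with neighbour $w'$. Call a vertex *straight* if it and its neighbours have degree two. All but $o(k)$ vertices are straight. Take a set of $D/4$ vertices closed under taking descendants. Its highest straight vertices head disjoint subtrees of total order at least $D/5$. There are $o(k)$ such subtrees, since each contains a leaf. So at most $j$ of them, with roots $a_i$, have total order at least $21j$.

Send the $a_i$ to the ends in $X$ of distinct bridges. Embed their descendants along these bridges and then in $O$, using (9) and avoiding the ears and the other bridges.

Let $T'$ be $T$ without $w$ and without the proper descendants of the $a_i$. Then $|T'|\le k-20j$. Adding $w'$ and the $a_i$ to a suitable colour class gives a vertex cover $P$ of $T'$ with
$$|P|\le(|T'|+j+1)/2\le|X| .$$
Almost all of $T'$ lies on long paths of degree-two vertices. Choose $j'$ straight vertices outside $P$, far from each other and from the $a_i$. Embed each of them, with its two neighbours, as an ear. Delete these $j'$ vertices from $T'$ to get a forest $F$. Let $\Gamma$ consist of $k/100$ further straight vertices in $P$ and $k/100$ outside $P$, at pairwise distance at least three.

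Remove the bridge vertices from $Y$. Move all but $|P|$ vertices of $X$ into $Y$, keeping the prescribed images in $X$. By (10), the two sets together have at least $|F|$ vertices. So Lemma 8 embeds $F$. The leaf $w$ can be postponed. Thus $T\subseteq G$, a contradiction.

## 8. Leafy trees

From now on $T$ has at least $ck$ leaves.

Suppose $T$ has a vertex cover $P$ of size $k/2-\Omega(k)$. At most $|P|$ vertices outside $P$ are non-leaves. We could then embed $P$ in $X_0$ and these non-leaves in a disjoint half of $C$ greedily, postponing the other leaves. So by König's theorem, $T$ has a matching missing only $o(k)$ vertices. Hence all but $o(k)$ leaves have distinct neighbours, and:

**(M)** If $F$ is a union of components of $T$ minus at most two vertices, every independent set in $F$ has size at most $|F|/2+o(k)$.

Call $T$ *bushy* if all branches at the centroid $r$ have order $o(k)$.

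### 8.1 Exact embedding

**Lemma 9.** *We have $T\subseteq G$ in each of the following cases.*

**(i)** *$f\le0$.*

**(ii)** *$f\ge1$, and some $x\in X$ is adjacent to $f$ exits.*

**(iii)** *$f\ge1$, some $x\in X$ is adjacent to $j$ exits, and some matching of at least $f-2j$ edges from $N(x)\cap Y$ to $L\setminus X$ avoids these exits. Moreover, $j=0$ or $T$ is bushy.*

*Proof.* In (iii) we may assume $j\le\lceil f/2\rceil$. Put $q=\lceil f/2\rceil-j$, and keep exactly $\max(0,2q-1)$ matching edges. In the other cases put $q=0$. In (i), take any $x\in X$.

We first *export* some branches at a vertex $r'$. In (ii), root $T$ and let $r'$ head a minimal subtree of order at least $\gamma^2D/8$. By (M), at most $f$ branches below $r'$ have total order between $2f$ and $\gamma^2D/4$. In (iii) with $j\ge1$, let $r'=r$, and take at most $j$ branches of total order between $2j$ and $\gamma^2D/4$. Embed these branches with their roots at the exits and their other vertices in $O$, avoiding the matching. Let $T'$ be the rest of $T$.

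Choose $ck/3$ leaves of $T$ that lie in $T'$, belong to one colour class, and have distinct neighbours. Choose a vertex $v$ such that each branch at $v$ contains at most half of them, taking $v=r$ if $T$ is bushy. If nothing was exported, put $r'=v$.

Split the branches at $v$ into two groups, each with at least a third of the chosen leaves. Interchange the two colours in one group. This gives a proper colouring of $T'-v$ with at least $ck/9$ chosen leaves in each class. Adding $v$ and $r'$ to a suitable class gives a vertex cover $P$ of $T'$ with
$$|P|\le\left\lfloor\frac{|T'|+|\{v,r'\}|}2\right\rfloor\le|X|+q .$$
Here we used $v=r'$ in (i) and (iii), and $|T'|\le2|X|-1$ in (ii).

Postpone the chosen leaves outside $P$. By (M), at most $k/2-ck/10$ vertices outside $P$ remain. Let $\Gamma$ consist of $ck/20$ chosen leaves in $P$ whose neighbours lie outside $P$ and have degree at most $100/c$. Call these neighbours *stems*.

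Take $X'\subseteq X$ of size $\min(|X|,\lceil(k+1)/2\rceil)$ containing $x$. Let $Y'$ be the rest of $X\cup Y$, without the used exits and the matching. Embed the remaining tree, apart from $\Gamma$, by Lemma 8(a). Send $r'$ to $x$, and make every other choice uniformly at random.

Let $y$ be the end in $N(x)\cap Y$ of a matching edge. Say that $y$ *suits* a stem if $y$ is adjacent to the images of all its embedded neighbours. This fails with probability at most $(100/c)\cdot6\sqrt\gamma<1/4$. So if $q\ge1$, in some outcome more than half of the vertices $y$, hence at least $q$, each suit at least half of the stems.

Move $q$ distinct stems to such vertices $y$, and put their leaves in $\Gamma$ on the other ends of the matching edges. At most $|X'|$ vertices of $P$ are left. Lemma 8(b), with these vertices $y$ added to $Y'$, completes the embedding. ∎

So $f\ge1$ for every cell, and $|X_0|,|Y_0|=k/2+o(k)$. Moreover,
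$$e(N,X\cup Y)=o(k^2)\quad\text{for every set $N$ of at most $k$ vertices outside $X\cup Y$.}\tag{12}$$
Otherwise there would be a matching of size $\Omega(k)$ from $Y_0$ to $L\setminus X$, and (iii) would apply with $j=0$ and any $x\in X_0$.

### 8.2 Embedding small branches at one vertex

**Lemma 10.** *Let $\mathcal F$ be a family of branches at one vertex of $T$, each of order $o(k)$, with total order $m=\Omega(k)$. Let $N,W_0$ be disjoint sets with $|N|\le k$, $|W_0|=O(k)$ and $e(N,W_0)=o(k^2)$. Suppose that either*

**(a)** *$m\le k/2$, and $\mathcal F$ has no embedding in $G-W_0$ with all roots in $N$; or*

**(b)** *$m=k$, $W_0=\{x\}$ with $x\in L$, and $N\subseteq N(x)$.*

*Then there are sets $Z$ and $S'$, with $N\cap L\subseteq Z\subseteq L$ and $S'\subseteq N\cap S$, such that*
$$|Z|\le m/2+o(k),\qquad|S'|\ge|N|-m/2-o(k),\qquad e(S',L\setminus Z)=o(k^2).$$

*Proof.* Fix $\alpha\ll\alpha_1\ll\alpha_2\ll\min(c,m/k)$. It suffices to prove the conclusion with errors $2\alpha_2k$ and $\alpha_2k^2$.

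Select $\min(k,d(v))$ arcs out of each $v\in N$; in this proof, "arc" means a selected arc. Let $W$ consist of $W_0\cup N$ and the at most $k/\alpha$ vertices receiving $\alpha k$ or more arcs. We embed the branches in increasing order of their proportion of leaves of $T$. Let $m'$ denote the total order still unembedded.

Suppose $N'\subseteq N$ and $Q$ are disjoint sets of unused vertices outside $W_0$, with at least $2\alpha k^2$ arcs from $N'$ to $Q$. Then we can make a *move*: we can embed the next branch with its root in $N'$, and with either

- its root class in $N'$ and its other class in $Q$, or
- all its other vertices outside $W$.

To see this, let $j=o(k)$ bound the orders of the branches. Apply Lemma 3 to $W$ together with the used vertices. If a vertex of $N'$ has $j$ neighbours in the core, the second option is possible. Otherwise at least $\alpha k^2/2$ arcs go from $N'$ to a subset of $Q$ of size $O(k)$. They contain a subgraph of minimum degree $\Omega(k)$, which gives the first option.

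The non-root vertices used under the second option receive at most $\alpha k^2$ arcs in total.

**Phase 1.** Make moves from the unused part of $N\cap S$ to the unused part of $L\setminus(N\cup W_0)$, for as long as possible. Let $m_1$ be the order embedded. Let $S'$ be the unused part of $N\cap S$. Let $Z$ consist of $N\cap L$ and the large vertices used under the first option. Then $e(S',L\setminus Z)\le4\alpha k^2$, and by (M),
$$|Z|\le|N\cap L|+m_1/2+o(k),\qquad|S'|\ge|N\cap S|-m_1/2-o(k).$$
We are done unless $|N\cap L|>(m-m_1)/2+\alpha_2k$. In that case we complete the embedding, which is a contradiction.

**Phase 2.** While $m'>\alpha_1k$, make moves from the unused part $N'$ of $N\cap L$ to the unused vertices outside $(N\cap L)\cup W_0$. By (M), we always have $|N'|\ge\alpha_2k/2$. Each vertex of $N'$ has at least $k-m+m'$ arcs to unused vertices.

If no move is possible, then $G[N']$ has a non-empty subgraph of minimum degree at least $k-m+m'-4\sqrt\alpha\,k$. Finish greedily inside it. In case (b) we first postpone the remaining leaves, of which there are at least $cm'/2$ by our ordering.

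**Phase 3.** Otherwise, undoing moves if necessary, we may assume $m'=\alpha_1k+o(k)$. Keep exactly $m'$ arcs to unused vertices from each vertex of $N'$. By averaging, some $N''\subseteq N'$ of size $m'$ spans at most $m'^2/10$ of these arcs. Now hold the value $m'$ fixed, and make moves from the unused part of $N''$ to the unused vertices outside $N''\cup W_0$. By (M), the number of arcs between these sets is always at least
$$(m'/2)^2-m'^2/10-\alpha k^2-o(k^2)\ge2\alpha k^2 .$$
So all branches get embedded. ∎

### 8.3 Trees that are not bushy

Suppose some branch at $r$ has order at least $ck$. Then every vertex has a branch of that order. By (M), $T$ has maximum degree at most $(1-c)k/2+o(k)$.

**Claim.** *No edge $uz$ has $u\in X\cup Y$ and $z\in L\setminus X$.*

*Proof.* Suppose $uz$ is such an edge. Root $T$ at $r$, and take a minimal subtree of order above $D/4$. Keep it if all its child subtrees have order $o(k)$. Otherwise replace it by its largest child subtree. Let the chosen subtree have root $b$ and order $m$, and let $a$ be the parent of $b$. Then $\Omega(k)\le m\le(k+1)/2$. Send $a$ to $u$ and $b$ to $z$.

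If $m\le D/4$, embed all branches below $b$ in $O$, using (9).

Otherwise let $N$ be the set of neighbours of $z$ outside $X\cup Y$, or $k$ of them if there are more. Then $|N|\ge200D-o(k)$. Choose a family $\mathcal F$ of branches below $b$ of total order $0.6|N|+o(k)$, or all of them if $m-1\le0.6|N|$.

This family embeds outside $X\cup Y\cup\{z\}$ with its roots in $N$. If not, (12) and Lemma 10(a) give $|Z|\le0.3|N|+o(k)$ and $|S'|\ge0.7|N|-o(k)$. All but $16D+o(k)$ vertices of $S'$ contribute $1-o(1)$ to the left side of (2). So $0.1|N|\le16D+o(k)$, which is false.

In both cases we have embedded $\Omega(k)$ vertices outside $C$. Let $n_a$ and $n_b$ count the unembedded neighbours of $a$ and $b$. We have $d(u,C)\ge(1/2-2\gamma)k\ge n_a+\Omega(k)$. If $n_b>0$, then $d(z,C)\ge k-|N|-o(k)$, and (M) gives
$$n_b\le k/4-0.3|N|+o(k),\qquad n_a+n_b\le k/2-0.3|N|+o(k).$$
So $d(z,C)\ge n_b+\Omega(k)$. Also $\max(d(u,C),d(z,C))\ge n_a+n_b+\Omega(k)$: use $u$ if $|N|\ge k/10$, and $z$ otherwise. By Hall's theorem, these neighbours can be embedded at distinct vertices of $C\setminus\{u,z\}$.

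Extend each of their branches greedily, alternating between $X_0$ and $Y_0$. By (M), each side receives at most $k/2-\Omega(k)$ vertices, so this succeeds. Thus $T\subseteq G$, a contradiction. ∎

By the claim, $Y\subseteq S$, and (2) with $Z=X$ reads
$$\sum_{y\in S}\bigl[\phi(d(y))-\phi(d(y,L\setminus X))\bigr]\le|X| .$$
Each non-exit $y$ contributes at least $d(y,X)/|X|$. Indeed, if $y\in Y$, it contributes $1$. Otherwise $d(y,X)\le|X|-\gamma k$ and $\phi(d(y,L\setminus X))\le\gamma$, so by concavity it contributes at least
$$\frac{(1-\gamma)\,d(y,X)}{|X|-\gamma k}\ge\frac{d(y,X)}{|X|}.$$
Hence some $x\in X$ has at most $|X|$ non-exit neighbours outside $X$. It has at least $k+1-|X|$ neighbours outside $X$, so it is adjacent to $f$ exits. Lemma 9(ii) gives a contradiction.

### 8.4 Bushy trees

For bushy $T$ we choose the cell afresh. For $x\in L$ put
$$h(x)=\sum_{y\in N(x)\cap S}\frac{\phi(d(y))}{d(y)} .$$
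Then $\sum_{x\in L}h(x)\le n$, and the term for $y$ is at least $1/\max(d(y),D)\ge1/k$.

Let $u\in L$ satisfy $h(u)\le1+o(1)$. Apply Lemma 10(b) to the branches at $r$ and to $k$ neighbours of $u$. At least $k/2-o(k)$ small neighbours of $u$ have all but $o(k)$ of their neighbours in $Z$, where $|Z|\le k/2+o(k)$. These already contribute $1-o(1)$ to $h(u)$, so all these bounds are asymptotically tight. Since $u$ has a small neighbour, $d(u)=k$. We conclude:

**(H)** $h(u)=1+o(1)$ and $d(u,S)=k/2+o(k)$. All but $o(k)$ small neighbours $y$ of $u$ satisfy $|N(y)\triangle(N(u)\cap L)|=o(k)$.

The symmetric matrix $\pi(x,u)=|N(x)\cap N(u)\cap S|/k^2$ on $L$ has row sums at most $1$. So some $x\in L$ satisfies
$$\sum_u\pi(x,u)\,(h(u)-1)^+\le1-h(x).\tag{13}$$
Otherwise, summing over the non-empty set $\{x:h(x)\le1\}$ would give $\sum(h-1)^+>\sum(1-h)^+$, contradicting $\sum h\le n$.

This vertex has $h(x)\le1$, so it satisfies (H). Almost every large neighbour $u$ of $x$ therefore shares $k/2-o(k)$ small neighbours with $x$. The right side of (13) is $o(1)$, so almost every such $u$ has $h(u)\le1+o(1)$. Comparing (H) for $u$ and for $x$ gives $|N(u)\triangle N(x)|=o(k)$. Hence $N(x)$ is a cell.

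Define $X$, $Y$, $f$ and exits from this cell. By Lemma 9(i) we have $f\ge1$, and $x\in X$.

Let $x$ be adjacent to exactly $j$ exits. These include all its large neighbours outside $X$. Take a maximum matching between the non-exits in $N(x)\cap Y$ and $L\setminus(X\cup N(x))$. By König's theorem, this bipartite graph has a vertex cover with $q_1$ small and $q_2$ large vertices, where $q_1+q_2$ is the size of the matching.

At least $k+1-|X|-j-q_1$ neighbours of $x$ lie outside $X$, are non-exits, and are not in the cover. They are all small. Those in $Y$ have degree at most $|X|+j+q_2$, and the others have degree less than $|X|$. Since $h(x)\le1$,
$$k+1-|X|-j-q_1\le|X|+j+q_2 .$$
So the matching has at least $f-2j$ edges, and Lemma 9(iii) gives $T\subseteq G$. This final contradiction proves Theorem 1. ∎
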